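# A Short Proof that Optimal Ridge Risk Is Monotone Out of Distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Patil, Du and Tibshirani showed that the asymptotic risk of optimally tuned ridge regression increases with the data aspect ratio. Their result allows arbitrary distribution shift, nonlinear responses and negative penalties. We give a short, self-contained proof under the same assumptions. It uses no subsampling, no ensembles and no limit theorem from random matrix theory. The test risk is the derivative of a perturbed training objective, which one martingale computes. In the resulting formula, a larger aspect ratio raises the objective and shrinks the feasible set, and monotonicity follows. The same formula gives brief proofs of their sign criteria for the optimal penalty. We also show that one clause of the original theorem fails in some boundary cases, and we give a version without exceptions.

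## 1 Introduction

At a fixed level of regularization, more data can make a predictor worse. Tuning removes this effect for ridge regression. Patil, Du and Tibshirani (2024), cited below as PDT, established this even when the test distribution differs from the train distribution and the best penalty is negative. Their proof passes through ensembles of ridge estimators fitted on subsamples. This note asks two questions:

- **(Q1)** Can the risk formula, including its negative range, be derived from first principles in a few pages?
- **(Q2)** Can the behavior of the optimal risk and penalty be read directly from that formula?

Let $X\in\mathbb R^{n\times p}$ and $\mathbf y\in\mathbb R^n$ hold $n$ independent copies of a pair $(x,y)$. Let $(x_0,y_0)$ be an independent test pair, whose law may be different. The ridge estimator and its out-of-distribution (OOD) risk are
$$
\hat\beta^\lambda=(X^\top X/n+\lambda I)^\dagger X^\top \mathbf y/n,\qquad
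R(\hat\beta^\lambda)=\mathbb E[(y_0-x_0^\top\hat\beta^\lambda)^2\mid X,\mathbf y].
$$
We work in the limit $p/n\to\phi\in(0,\infty)$. Our target is the monotonicity theorem in Section 4.1 of PDT. It asserts that the optimally tuned risk has a deterministic equivalent that increases with $\phi$. When the regression vector does not shift, this equivalent also increases with the signal-to-noise ratio (SNR).

### 1.1 Summary of Results and Paper Outline

**Risk characterization.** Section 2 gives the risk formula, uniformly in the penalty (Proposition 1).

**Optimal regularization.** Section 3 recovers the three sign theorems of PDT (Theorem 2). This section is not needed for the main theorem.

**Optimal risk.** Section 4 contains the main theorem (Theorem 3). It also shows why the original claim "for all small $\epsilon$" needs a qualification (Example 4).

The supplement contains the proofs. They use only textbook tools, the deepest being Gordon's Gaussian comparison inequality.

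### 1.2 Related Work and Comparisons

| Step | PDT | This note |
|---|---|---|
| Risk for nonlinear responses | Ensemble asymptotics of Patil and Du (2023) | One resolvent entry (Lemma 5) |
| Lower limit of the penalty | Cited from LeJeune et al. (2022) | Proved (Lemma 6) |
| Negative penalties and uniformity | Fixed-point lemmas and equicontinuity | One use of Vitali's theorem |
| Monotonicity | Paths of equivalent ensembles | Inclusion of feasible sets |

**Behavior of optimal risk.** Nakkiran et al. (2021) proved monotonicity for isotropic Gaussian features. Patil and Du (2023) treated general features and responses through subsampling. Simon et al. (2024) gave an elementary argument for nonnegative penalties without shift, starting from a heuristically derived risk formula. The idea of comparing two sample sizes at equal effective regularization comes from these last two papers.

**Ridge risk characterization.** The formula in Proposition 1 is that of PDT, and the devices in our proof have precedents. Replacing population terms by samples one at a time is the interpolation of Cheng and Montanari (2024). Appending the response to the features is a familiar device, as is differentiating a perturbed resolvent (see Hastie et al., 2022). LeJeune et al. (2022) reach negative penalties by analytic continuation, assuming more than eight moments. Stark and Dörnemann (2026) give a recent resolvent calculus that covers positive penalties.

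**Smallest eigenvalue.** Bounds like Lemma 6 go back to Bai and Silverstein (1998). Our proof applies Gordon's inequality as in Davidson and Szarek (2001). It then compares high resolvent powers with a Gaussian model, following Brailovskaya and van Handel (2024), along the mixture interpolation of Knowles and Yin (2017).

## 2 Out-of-Distribution Risk Asymptotics

### 2.1 Data Assumptions

**Assumption A** (Train and test distributions). There are constants $K\ge1$ and $q>2$ for which the following hold.

- We have $x=\Sigma^{1/2}z$, where $z$ has i.i.d. entries of mean $0$ and variance $1$.
- The eigenvalues of $\Sigma$ and of $\Sigma_0=\mathbb E[x_0x_0^\top]$ lie in $[1/K,K]$.
- The moments $\mathbb E|z_1|^{2q}$, $\mathbb E|y|^{2q}$ and $\mathbb Ey_0^2$ are at most $K$.

The assumptions of PDT imply these. All laws may depend on $p$, and samples for different $p$ may be coupled in any way. No model links $y$ to $x$.

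Let $\beta,\beta_0$ be the population least squares coefficients, with mean squared residuals $\sigma^2,\sigma_0^2$. The population train and test losses are
$$
L(b)=\sigma^2+(b-\beta)^\top\Sigma(b-\beta),\qquad
L_0(b)=\sigma_0^2+(b-\beta_0)^\top\Sigma_0(b-\beta_0),
$$
so $R(\hat\beta^\lambda)=L_0(\hat\beta^\lambda)$.

We write $\overline{\rm tr}={\rm tr}/p$, $|\cdot|$ for the Euclidean norm, and $r_{\min}$ for the least eigenvalue of $\Sigma$. The relation $\simeq$ means that the difference tends to zero almost surely. Positive constants $c,C$ do not depend on $p$.

### 2.2 Deterministic Equivalent of the Risk

We take the effective regularization $\mu>-r_{\min}$ as the basic variable, which makes every quantity explicit. Put
$$
\gamma(\mu)=\phi\,\overline{\rm tr}[\Sigma(\Sigma+\mu)^{-1}],\quad
d(\mu)=\overline{\rm tr}[\Sigma^2(\Sigma+\mu)^{-2}],\quad
d_0(\mu)=\overline{\rm tr}[\Sigma_0\Sigma(\Sigma+\mu)^{-2}].
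$$
The penalty that corresponds to $\mu$ is $\Lambda(\mu)=\mu(1-\gamma(\mu))$. It satisfies
$$
\Lambda'=1-\phi d<1,\qquad \Lambda(0)=0,\qquad \Lambda(\mu)\ge\mu-\phi K. \tag{1}
$$
Since $d$ decreases from $\infty$ to $0$, the function $\Lambda$ is convex and has a unique minimizer $\mu_{\min}\in(-r_{\min},K\sqrt\phi\,]$. Since $d(0)=1$, this minimizer has the sign of $\phi-1$. Set
$$
\lambda_{\min}=\Lambda(\mu_{\min})\in[-K-\phi K,\,0].
$$
This is the lower limit defined in the supplement of PDT. (The display in their main text omits a factor $\mu_{\min}$.)

Each $\lambda>\lambda_{\min}$ equals $\Lambda(\mu)$ for exactly one $\mu>\mu_{\min}$. With $b_\mu=(\Sigma+\mu)^{-1}\Sigma\beta$, define
$$
\mathscr R(\lambda,\phi)=\rho(\mu,\phi):=L_0(b_\mu)+\tilde v\,L(b_\mu),\qquad
\tilde v=\frac{\phi\,d_0(\mu)}{1-\phi\,d(\mu)}. \tag{2}
$$
Expanding the squares gives the four risk components of PDT.

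**Proposition 1** (Uniform deterministic equivalent). *Under Assumption A, for every $\epsilon>0$,*
$$
\sup_{\lambda\ge\lambda_{\min}+\epsilon}\big|R(\hat\beta^\lambda)-\mathscr R(\lambda,\phi)\big|\to0\quad\text{almost surely.}
$$

One consequence of (2) is used twice below. The factor $\tilde v$ is strictly decreasing in $\mu$. If $\beta_0=\beta$, both $L(b_\mu)$ and $L_0(b_\mu)$ are smallest at $\mu=0$. Hence
$$
\phi<1,\quad \beta_0=\beta,\quad \lambda<0\quad\Longrightarrow\quad\mathscr R(\lambda,\phi)\ge\mathscr R(0,\phi), \tag{3}
$$
and the inequality is strict unless $\beta=0$ and $\sigma=0$.

## 3 Properties of Optimal Regularization

Suppose that $\phi\ne1$ and $(\beta,\sigma)\ne(0,0)$. Then $\rho\to\infty$ as $\mu\downarrow\mu_{\min}$, so $\mathscr R$ has a minimizer $\lambda^*\in(\lambda_{\min},\infty]$. Let $\mu_0$ correspond to $\lambda=0$, and put
$$
A=\mu(\Sigma+\mu)^{-1},\qquad m_k=\sigma^2+\beta^\top\Sigma A^k\beta,\qquad t_k=\overline{\rm tr}[\Sigma A^k].
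$$
The alignment conditions of PDT are
$$
m_2/m_3>t_2/t_3\quad\text{for all }\mu\ge\mu_0, \tag{4}
$$
$$
\beta^\top\Sigma^2(\Sigma+\mu)^{-2}(\beta_0-\beta)>0\quad\text{for all }\mu\ge0. \tag{5}
$$

**Theorem 2** (Sign of the optimal penalty).

1. *If $\beta_0=\beta$, and either $\phi<1$ or $\Sigma_0=I$, then $\lambda^*\ge0$.*
2. *If $\phi>1$, $\Sigma_0=\Sigma$, (4) holds, and either $\beta_0=\beta$ or (5) holds, then $\lambda^*<0$.*
3. *If $\phi>1$, $\beta_0=\beta$, $\Sigma=I$ and $\beta^\top\Sigma_0\beta>\overline{\rm tr}[\Sigma_0]\big(|\beta|^2+\sigma^2(1+1/\mu_0)^3\big)$, then $\lambda^*<0$.*
4. *If $\phi<1$, $\Sigma_0=\Sigma$, (5) holds and $\sigma\le c\,\beta^\top(\beta_0-\beta)$ for a suitable $c=c(K,\phi)$, then $\lambda^*<0$.*

PDT divide the quadratic forms in $\beta$ by $p$ in their conditions. Read literally, those conditions imply the ones above. We include the endpoint $\mu_0$ in (4), since their proof uses it. Part 4 quantifies their hypothesis $\sigma^2=o(1)$.

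## 4 Properties of Optimal Risk

### 4.1 Optimal Risk Monotonicity

For $\epsilon\ge0$, let
$$
V_\epsilon(\phi)=\inf_{\lambda>\lambda_{\min}(\phi)+\epsilon}\mathscr R(\lambda,\phi).
$$
When $\phi$ varies, the train and test distributions are held fixed. The SNR varies by rescaling $\beta$, with $\phi,\sigma,\sigma_0$ fixed.

**Theorem 3** (Monotonicity of the optimal OOD risk). *Under Assumption A, the following hold.*

1. *(Equivalence) For every $\epsilon>0$, $\ \inf_{\lambda\ge\lambda_{\min}+\epsilon}R(\hat\beta^\lambda)\simeq V_\epsilon(\phi)$.*
2. *(Monotonicity) For every $\epsilon\ge0$, $V_\epsilon$ is nondecreasing in $\phi$. If $\beta_0=\beta$, it is nondecreasing in the SNR, and $V_0$ is strictly increasing in the SNR when $\sigma>0$.*
3. *(Removing the margin) There is $\epsilon_0>0$, independent of $p$, such that $V_\epsilon=V_0$ for all $\epsilon\le\epsilon_0$ in each of these cases:*
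   - *(a) $\phi<1$ and $\beta_0=\beta$;*
   - *(b) $\phi>1$ and $\mathbb Ey^2\ge c$;*
   - *(c) $\sigma^2\ge c$ and $r_{\min}+\mu_{\min}\ge c$. The second bound is automatic if $\phi\ge1$ or $\Sigma=I$.*

Monotonicity in $\phi$ is meant in the weak sense, as in the proof of PDT. For example, $V_\epsilon$ is constant when $\beta=0$.

### 4.2 Role of the Margin

PDT state Part 1 with $V_0$ on the right, for all small $\epsilon$. By Part 1, that statement is equivalent to the deterministic condition $V_\epsilon-V_0\to0$. So Theorem 3 yields it in every instance where it is true, and Part 3 verifies the condition in the standard settings. The condition can fail, even with positive noise.

**Example 4** (One isolated eigenvalue). Take Gaussian linear models with $\phi=1/4$, $\Sigma=\Sigma_0={\rm diag}(1/4,1,\dots,1)$, $\beta=e_2$, $\beta_0=Te_2$ and $\sigma=\sigma_0=1$. Write $u=1/(1+\mu)$. For each $\epsilon>0$, uniformly on $\mu\ge-1/4+\epsilon$, we have $\phi d\to u^2/4\le4/9$ and
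$$
\rho\to f(u)=1+(T-u)^2+\frac{u^2\,(1+(1-u)^2)}{4-u^2}.
$$
In particular $\mu_{\min}\to-1/4$. Fix $T$ so large that $f$ is strictly decreasing on $[0,4/3]$. By (1), $\lambda>\lambda_{\min}+\epsilon$ forces $\mu>-1/4+\epsilon$. So for every $\epsilon>0$,
$$
\liminf V_\epsilon\ge f\big(1/(3/4+\epsilon)\big)>f(4/3)\ge\limsup V_0 .
$$

## 5 Discussion

Formula (2) explains why the shift cannot affect monotonicity. At fixed $\mu$, the sample size enters only through $\tilde v$, which multiplies a nonnegative loss. The proof also explains why no response model is needed: $y$ is one coordinate among $p+1$, so it cannot spoil the concentration of quadratic forms. The argument relies on the objective being quadratic, and it does not address the lasso question raised by PDT.

---

# Supplement

## A Proofs in Section 2

**Proof of Proposition 1.** We use Lemmas 5 and 6, proved in Section D.

**Part (1) Large penalties.** Let $\mu>\mu_{\min}$ be a bounded deterministic sequence with $\lambda=\Lambda(\mu)\ge2$. Then $\mu>0$ and $s:=\lambda/\mu=1-\gamma\in[c,1]$. Convexity and $\Lambda(0)=0$ give $\Lambda'(\mu)\ge s$, so $\tilde v\le C$.

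Let $\Gamma$ and $\Gamma_0$ be the second moment matrices of $(x,y)$ and $(x_0,y_0)$, and let $\hat\Gamma$ be the sample version of $\Gamma$. At $a_b=(-b,1)$, their quadratic forms equal $L(b)$, $L_0(b)$ and $|\mathbf y-Xb|^2/n$, respectively. For $|t|\le c$, set
$$
\hat F(t)=\min_b a_b^\top(\hat\Gamma+\lambda I+t\Gamma_0)a_b,\qquad
F(t)=\min_b a_b^\top\big((s+t\tilde v)\Gamma+\lambda I+t\Gamma_0\big)a_b .
$$
Each minimum is the reciprocal of the last diagonal entry of the inverse matrix. The second matrix lies between $I$ and $CI$, so $F$ and $F''$ are bounded.

At $t=0$ the minimizers are $\hat\beta^\lambda$ and $b_\mu$. Inserting $\hat\beta^\lambda$ into the first problem and differentiating the second gives
$$
\hat F(t)\le\hat F(0)+tR(\hat\beta^\lambda),\qquad F(t)=F(0)+t\rho(\mu,\phi)+O(t^2). \tag{6}
$$

To compare $\hat F$ with $F$, consider
$$
f(t)=\frac1{s+t\tilde v}-1-\phi\,\overline{\rm tr}\Big[\Sigma\big((s+t\tilde v)\Sigma+\lambda I+t\Sigma_0\big)^{-1}\Big].
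$$
We have $sf(0)=1-s-\gamma=0$ and $s^2f'(0)=-\tilde v+\phi(\tilde vd+d_0)=0$, so $f(t)=O(t^2)$.

Adding the last row and column to the inverted matrix changes its inverse, padded with zeros, by a bounded matrix of rank one. So Lemma 5 applies with $D=\lambda I+t\Gamma_0$, scalar $s+t\tilde v$ and defect $\theta=O(t^2)+o(1)$. Applied to the last diagonal entry, it gives
$$
|\hat F(t)-F(t)|\le Ct^2+o(1)
$$
almost surely for each small $t$, including $t=0$. With (6), this yields
$$
t\,\big(R(\hat\beta^\lambda)-\rho(\mu,\phi)\big)\ge-Ct^2-o(1).
$$
Take $t=\pm1/j$ and let $j\to\infty$ to get $R(\hat\beta^\lambda)\simeq\rho(\mu,\phi)$.

**Part (2) All penalties.** Constants may now depend on $\epsilon$. Let $\mu_\epsilon$ correspond to $\lambda_{\min}+\epsilon$. By (1), $\mu_{\min}+\epsilon\le\mu_\epsilon\le C$. Put $\mu=\mu_\epsilon+\zeta$, where $\zeta$ ranges over the fixed convex domain
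$$
\Omega=\{\zeta\in\mathbb C:{\rm dist}(\zeta,[0,\infty))<\epsilon/4\}.
$$
Extend $L$ and $L_0$ to complex arguments as polynomials.

Every eigenvalue $r$ of $\Sigma$ satisfies $|r+\mu|\ge r+\mu_{\min}+\epsilon/2\ge(1+c)(r+\mu_{\min})$. Hence $\phi|d(\mu)|\le(1+c)^{-2}$, and $\rho(\mu,\phi)$ is holomorphic and uniformly bounded on $\Omega$. Also $|\Lambda'|\le2$ there, so ${\rm Re}\,\Lambda(\mu)\ge\lambda_{\min}+\epsilon/2$.

Write the singular value decomposition $X/\sqrt n=\sum_j\sqrt{\tau_j}\,u_jv_j^\top$ with all $\tau_j>0$. Away from its poles,
$$
\hat\beta^\lambda=\sum_j\frac{\sqrt{\tau_j}}{\tau_j+\lambda}\,\frac{u_j^\top\mathbf y}{\sqrt n}\,v_j .
$$
By Lemma 6, almost surely for large $p$ we have $|\tau_j+\Lambda(\mu)|\ge\max(\epsilon/4,\ \tau_j-C)$ on $\Omega$. By (8) below, $|\mathbf y|^2/n\le C$ eventually. Thus the functions
$$
\Delta_p(\zeta)=L_0(\hat\beta^{\Lambda(\mu)})-\rho(\mu,\phi)
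$$
are eventually holomorphic and uniformly bounded on $\Omega$.

By Part (1) and (1), almost surely $\Delta_p\to0$ at every rational $\zeta\ge2+K+\phi K$. Vitali's theorem says that a uniformly bounded holomorphic sequence on a domain converges locally uniformly if it converges on a set with a limit point in the domain. So $\Delta_p\to0$ uniformly on compact subsets of $[0,\infty)$.

For large real $\zeta$, we have $|\hat\beta^\lambda|\le|\mathbf y|/(2\sqrt{n\lambda})$ and $|b_\mu|+\tilde v\le C/\mu$. Both terms of $\Delta_p$ are then within $C\zeta^{-1/2}$ of $L_0(0)$. The convergence is therefore uniform on $[0,\infty)$. ∎

## B Proofs in Section 3

**Proof of Theorem 2.** Primes denote derivatives in $\mu$.

**Part (1).** The case $\phi<1$ is (3). Let $\phi>1$ and $\Sigma_0=I$. Then $\mu^2\phi d_0=\mu\Lambda'-\Lambda$, so $\mu^2\tilde v=\mu+h$ with $h=-\Lambda/\Lambda'$. In an eigenbasis of $\Sigma$,
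$$
\rho=\sigma_0^2+\sigma^2\tilde v+\sum_j\beta_j^2\,g_{r_j},\qquad g_r=\frac{\mu}{r+\mu}+\frac{rh}{(r+\mu)^2}.
$$
For $\lambda<0$ we have $h>0$ and $1+h'=\Lambda\Lambda''/\Lambda'^2<0$. Therefore
$$
g_r'=\frac{r(1+h')}{(r+\mu)^2}-\frac{2rh}{(r+\mu)^3}<0,
$$
and $\rho$ is strictly decreasing on this range.

**Part (2).** When $\Sigma_0=\Sigma$, formula (2) becomes
$$
\rho=L_0(\beta)+\Big(\frac{m_2}{\Lambda'}-\sigma^2\Big)+2\beta^\top A\Sigma(\beta_0-\beta). \tag{7}
$$
The derivative of the last term is twice the left side of (5). For the middle term, use
$$
\mu m_2'=2(m_2-m_3),\qquad \mu\Lambda'=\lambda+\phi t_2,\qquad \mu^2\Lambda''=2\phi(t_2-t_3).
$$
For $\lambda\ge0$, these identities and (4) give
$$
\frac\mu2\Big(\log\frac{m_2}{\Lambda'}\Big)'=1-\frac{m_3}{m_2}-\frac{\phi(t_2-t_3)}{\lambda+\phi t_2}\ \ge\ \frac{t_3}{t_2}-\frac{m_3}{m_2}>0 .
$$
So $\rho'>0$ for all $\lambda\ge0$.

**Part (3).** Put $u=\mu/(1+\mu)$, $w=1-\phi(1-u)^2$, $\bar r=\overline{\rm tr}[\Sigma_0]$ and $P=\beta^\top\Sigma_0\beta-\bar r|\beta|^2$. Up to a constant,
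$$
\rho=Pu^2+\bar r|\beta|^2u^2/w+\bar r\sigma^2/w .
$$
For $\lambda\ge0$ we have $\phi(1-u)\le1$, so $w\ge u$ and $dw/du\le2$. Hence $u^2/w$ is nondecreasing in $u$, and $d\rho/du\ge2u(P-\bar r\sigma^2/u^3)>0$.

**Part (4).** Since $\phi<1$, $\lambda$ and $\mu$ have the same sign. By (5) and (7), $\rho\ge L_0(\beta)$ for $\mu\ge0$. Put $\eta=\beta^\top(\beta_0-\beta)\in(0,C]$. At $\mu=-h$ with $0<h\le c$, (7) gives
$$
\rho\le L_0(\beta)-2h\eta+C(h^2+\sigma^2).
$$
Take $h$ to be a small multiple of $\eta$. The right side is below $L_0(\beta)$ once $\sigma/\eta$ is small enough. ∎

## C Proofs in Section 4

**Proof of Theorem 3.**

**Part (1) Equivalence.** Take infima in Proposition 1.

**Part (2) Monotonicity.** By (1), $\Lambda(\mu)-\lambda_{\min}=\int_{-r_{\min}}^\mu(1-\phi d)_+$ for $\mu>\mu_{\min}$, and the integral vanishes for smaller $\mu$. Hence
$$
V_\epsilon(\phi)=\inf\Big\{L_0(b_\mu)+\frac{d_0(\mu)\,L(b_\mu)}{1/\phi-d(\mu)}\ :\ \int_{-r_{\min}}^\mu(1-\phi d)_+>\epsilon\Big\}.
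$$
None of $b_\mu$, $d$, $d_0$ depends on $\phi$. As $\phi$ grows, the feasible set shrinks and the objective does not decrease. So $V_\epsilon$ is nondecreasing in $\phi$.

If $\beta_0=\beta=\alpha e$ for a fixed unit vector $e$, then $\rho=\sigma_0^2+\sigma^2\tilde v+\alpha^2B(\mu)$, where $B\ge0$ does not depend on $\alpha$. This gives monotonicity in the SNR. On $(\mu_{\min},\infty]$, the function $B$ can vanish only at $\mu=0$. If $\sigma>0$, then $V_0$ is attained on this interval, and not at $0$, where $\rho'=\sigma^2\tilde v'<0$. Lowering $\alpha^2$ therefore lowers $V_0$ strictly.

**Part (3) Removing the margin.** In case (a), take $\mu=-r_{\min}(1-\sqrt\phi)$. Then $\gamma(\mu)\le\sqrt\phi$, so $\lambda_{\min}\le\Lambda(\mu)\le-(1-\sqrt\phi)^2/K$. Now apply (3).

In case (b), the equation $\phi d(\mu_{\min})=1$ gives $\mu_{\min}\ge r_{\min}(\sqrt\phi-1)$. Hence $L(b_\mu)\ge c\,\mathbb Ey^2$ for $\mu>\mu_{\min}$.

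So in both (b) and (c), we have $L(b_\mu)\ge c$ and $\Lambda''\le C$ on $(\mu_{\min},\infty)$. Integrating $(\Lambda'^2)'\le2C\Lambda'$ gives $(1-\phi d)^2\le2C(\lambda-\lambda_{\min})$. Since $d_0\ge d/K^2$, it follows that $\mathscr R\ge c/\sqrt\epsilon$ on $(\lambda_{\min},\lambda_{\min}+\epsilon]$ for small $\epsilon$. For $\epsilon\le\epsilon_0$ this exceeds $K$, whereas $\mathscr R(\infty,\phi)=\mathbb Ey_0^2\le K$. That interval does not affect the infimum. ∎

## D Technical Lemmas

### D.1 Resolvent of the Augmented Sample

For martingale differences $\xi_i$ and $r\ge2$, Burkholder's inequality gives $\|\max_k|\sum_{i\le k}\xi_i|\|_{L^r}^2\le C_r\sum_i\|\xi_i\|_{L^r}^2$. Since $q>2$, Markov's inequality and Borel–Cantelli then give
$$
\max_i\|\xi_i\|_{L^q}\le C/n\quad\Longrightarrow\quad\max_{k\le n}\Big|\sum_{i\le k}\xi_i\Big|\to0\ \text{ almost surely.} \tag{8}
$$
The vector $w=(x,y)$ satisfies, for symmetric $B$,
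$$
\|w^\top Bw\|_{L^q}\le C\,{\rm tr}B\quad(B\succeq0),\qquad {\rm Var}(w^\top Bw)\le Cn\quad(\|B\|\le1). \tag{9}
$$
For the first bound, diagonalize $B$ and use $\|a^\top w\|_{L^{2q}}\le C|a|$, which follows from Burkholder's inequality. For the second, write $w^\top Bw=z^\top B'z+2y\,a^\top x+by^2$. The first term has variance at most $C\|B'\|_F^2\le Cn$, and the other two are bounded in $L^2$.

**Lemma 5** (Resolvent equivalent). *Let $D\succeq I$, $s\in(0,2]$, and $A\succeq0$ with ${\rm tr}A\le1$ be deterministic sequences. Put $G_0=(s\Gamma+D)^{-1}$ and $\theta=|1/s-1-{\rm tr}[\Gamma G_0]/n|$. Then, almost surely,*
$$
\big|{\rm tr}\big[A\big((\hat\Gamma+D)^{-1}-G_0\big)\big]\big|\le C\theta+o(1).
$$

**Proof.** Interpolate between $G_0$ and $G_n=(\hat\Gamma+D)^{-1}$ by
$$
G_k=\Big(D+s\big(1-\tfrac kn\big)\Gamma+\tfrac1n\sum_{i\le k}w_iw_i^\top\Big)^{-1},\qquad T_k=\tfrac1n{\rm tr}[\Gamma(G_k-G_0)].
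$$
Let $H$ be $G_k$ with the term $i=k$ left out. It depends only on $w_1,\dots,w_{k-1}$, and $0\prec H\preceq I$. Put $s_k=(1+w_k^\top Hw_k/n)^{-1}\in(0,1]$. The resolvent identity and the Sherman–Morrison formula give, in operator norm,
$$
G_{k-1}=H-\tfrac snH\Gamma H+O(n^{-2}),\qquad G_k=H-\tfrac{s_k}nHw_kw_k^\top H .
$$
Write $Q_k=w_k^\top HAHw_k$, and let $\mathbb E_{k-1}$ condition on the first $k-1$ samples. Then
$$
{\rm tr}[A(G_k-G_{k-1})]=\tfrac1n\big(s\,\mathbb E_{k-1}Q_k-s_kQ_k\big)+O(n^{-2}).
$$
By (9), this increment is $O(1/n)$ in $L^q$. Moreover,
$$
|s-s_k|\le2\Big|\frac1s-\frac1{s_k}\Big|\le2\Big(\theta+|T_{k-1}|+\frac Cn+\frac{|w_k^\top Hw_k-{\rm tr}[\Gamma H]|}n\Big).
$$
By (9) and Cauchy–Schwarz, the conditional mean of the increment has absolute value at most $(C/n)(\theta+|T_{k-1}|+n^{-1/2})$. Apply (8) to the centered increments. Almost surely, uniformly in $k$,
$$
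|{\rm tr}[A(G_k-G_0)]|\le C\theta+o(1)+\frac Cn\sum_{j<k}|T_j| .
$$
For $A=\Gamma/{\rm tr}\,\Gamma$, the discrete Gronwall inequality gives $\max_k|T_k|\le C\theta+o(1)$. Substituting this bound proves the lemma for general $A$. ∎

### D.2 Smallest Nonzero Eigenvalue

We use Gordon's inequality in the form given by Thrampoulidis, Oymak and Hassibi (2015). Let the matrix $W$ and the vectors $g,h$ have independent standard Gaussian entries, and let $\mathcal U,\mathcal V$ be compact. Then for every $t$,
$$
\mathbb P\Big(\min_{u\in\mathcal U}\max_{v\in\mathcal V}u^\top Wv<t\Big)\le2\,\mathbb P\Big(\min_{u\in\mathcal U}\max_{v\in\mathcal V}\big(|v|\,g^\top u+|u|\,h^\top v\big)\le t\Big). \tag{10}
$$

**Lemma 6** (Lower spectral edge). *Let $\ell=-\lambda_{\min}$ and $\delta>0$. Almost surely, for all large $p$, every nonzero eigenvalue of $X^\top X/n$ is at least $\ell-\delta$.*

**Proof.** We may assume $\ell>\delta$, so $\phi\ne1$. Write $X=Z\Sigma^{1/2}$. Let $Y$ be whichever of $X/\sqrt n$ and its transpose has fewer rows, and let $\tau$ be the least eigenvalue of $YY^\top$. By Borel–Cantelli, it suffices to show that $\mathbb P(\tau<\ell-\delta)$ is summable. The bounds below hold for large $n$ and $p/n$ near $\phi$, uniformly in $\Sigma$.

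**Part (1) Gaussian entries.** By Gaussian concentration, if $\|B\|\le C$, then $|Bg|^2/n$ is within any fixed tolerance of ${\rm tr}[B^\top B]/n$ outside an event of probability $e^{-cn}$. We write $\approx$ for such approximations.

If $\phi>1$, take $W=Z$, let $\mathcal U$ be the unit sphere, and let $\mathcal V=\{v:|\Sigma^{-1/2}v|\le1\}$. The left min-max in (10) equals $\sqrt{n\tau}$. Put $\mu=\mu_{\min}>0$, so that $\phi d=1$ and $\phi\,\overline{\rm tr}[\Sigma(\Sigma+\mu)^{-2}]=(\gamma-1)/\mu\ge c$. On the right of (10), choose
$$
v=\frac{\Sigma(\Sigma+\mu)^{-1}h}{|\Sigma^{1/2}(\Sigma+\mu)^{-1}h|}.
$$
This gives the lower bound
$$
\frac{h^\top v-|v||g|}{\sqrt n}\approx\frac{\gamma-1}{\sqrt{(\gamma-1)/\mu}}=\sqrt\ell .
$$

If $\phi<1$, take $W=Z^\top$, let $\mathcal U=\{\Sigma^{1/2}a:|a|=1\}$, and let $\mathcal V$ be the unit sphere. The left min-max is again $\sqrt{n\tau}$. Let $\mu$ correspond to the penalty $-\ell+\delta/2$. Then $\mu<0$, $\gamma<1$ and $r_{\min}+\mu\ge\delta/2$. By Cauchy–Schwarz,
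$$
|g^\top u|\le|(\Sigma+\mu)^{-1/2}\Sigma^{1/2}g|\,\sqrt{|u|^2+\mu}.
$$
Choose $v=h/|h|$. Up to the tolerance, the right min-max divided by $\sqrt n$ is at least
$$
\min_u\Big(|u|-\sqrt{\gamma(|u|^2+\mu)}\Big)\ge\sqrt{(1-\gamma)(-\mu)}=\sqrt{\ell-\delta/2},
$$
again by Cauchy–Schwarz. In both cases $\mathbb P(\tau<\ell-\delta)\le e^{-cn}$.

**Part (2) Entries bounded by $2n^{1/3}$.** Put
$$
G=(I+YY^\top)^{-1},\qquad k=\lceil n^{1/10}\rceil,\qquad \Phi={\rm tr}\,G^k .
$$
We first bound the third derivative of $\Phi$ in one entry $z_{ij}$.

Adding $\eta\sqrt{n/K}$ to $z_{ij}$ adds $\eta\,ab^\top$ to $Y$, where $\{a,b\}=\{e_i,\Sigma^{1/2}e_j/\sqrt K\}$. Let $U=G^{1/2}[a,\ Yb]$, whose two columns have norm at most $1$. By the Woodbury formula, $G$ becomes $G^{1/2}(I+UNU^\top)G^{1/2}$, where
$$
N=-(I+EU^\top U)^{-1}E,\qquad E=\begin{pmatrix}\eta^2|b|^2&\eta\\ \eta&0\end{pmatrix}.
$$
For complex $|\eta|\le c$, the matrix $N$ is holomorphic in $\eta$ and $\|N\|\le C|\eta|$.

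Put $\omega_{ij}={\rm tr}[U^\top G^kU]$. Hölder's inequality gives $\|U^\top G^tU\|\le2\omega_{ij}^{t/k}$ for $1\le t\le k$. Expand the trace of the $k$th power of the new $G$. A term with $m\ge1$ factors $N$ has the form
$$
{\rm tr}\prod_{l=1}^m\big(NU^\top G^{t_l}U\big),\qquad t_l\ge1,\quad\sum_l t_l=k,
$$
so its modulus is at most $2(2\|N\|)^m\omega_{ij}$. Hence $\Phi$ changes by at most $2(1+C|\eta|)^k\omega_{ij}\le C\omega_{ij}$ for $|\eta|\le c/k$. Since $n^{1/3}=o(\sqrt n/k)$, Cauchy's estimate bounds the third derivative in $z_{ij}$ by $Ck^3n^{-3/2}\omega_{ij}$ on all of $[-2n^{1/3},2n^{1/3}]$.

Both $\sum_{ij}aa^\top$ and $\sum_{ij}bb^\top$ are at most $CnI$. Therefore
$$
\sum_{ij}\omega_{ij}\le Cn\,{\rm tr}[G^{k+1}(I+YY^\top)]=Cn\,\Phi .
$$

Let $P_1$ be the law of the entries. Let $P_0$ be the standard Gaussian law, conditioned on $[-n^{1/3},n^{1/3}]$ and rescaled to variance $1$. Write $\mathbb E_t$ for expectation when the entries are i.i.d. with law $tP_1+(1-t)P_0$. The two laws share their first two moments and have bounded third absolute moments. Taylor expansion at $z_{ij}=0$ gives
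$$
\frac{d}{dt}\mathbb E_t\Phi=\sum_{ij}\mathbb E_t\int\Phi\;d(P_1-P_0)(z_{ij})\le Ck^3n^{-1/2}\,\mathbb E_t\Phi .
$$
As $k^3n^{-1/2}\to0$, we get $\mathbb E_1\Phi\le2\,\mathbb E_0\Phi$.

Part (1) applies under $P_0$, because the conditioning event for the whole matrix has probability at least $1/2$ and the rescaling increases $\tau$. Since $(1+\tau)^{-k}\le\Phi\le n(1+\tau)^{-k}$, Markov's inequality yields
$$
\mathbb P(\tau<\ell-\delta)\le2n(1+\ell-\delta)^k\big[(1+\ell-\delta/2)^{-k}+2e^{-cn}\big]\le e^{-ck}.
$$

**Part (3) General entries.** Delete every row (if $\phi<1$) or column (if $\phi>1$) of $Z$ that has an entry larger than $n^{1/3}$ in modulus. The deletions are independent and each has probability $O(n^{-1/3})$. By Chernoff's bound, at most $n^{3/4}$ occur, outside an event of probability $e^{-n^{3/4}}$.

Deleting rows decreases $X^\top X$. For columns, let $J$ be the set kept and put $\Sigma'=((\Sigma^{-1})_{JJ})^{-1}$. This is a Schur complement, so $a^\top\Sigma a\ge a_J^\top\Sigma'a_J$ for all $a$. Hence
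$$
XX^\top\succeq Z_J\Sigma'Z_J^\top .
$$
By interlacing for the inverses, $\Sigma'$ has spectrum in $[1/K,K]$. For the same reason, replacing $\Sigma$ by $\Sigma'$ changes $\Lambda$ by $o(1)$ at the original point $\mu_{\min}>0$. Since $-\ell=\min\Lambda$, the value of $\ell$ drops by at most $o(1)$.

Given the deleted set, the remaining entries are i.i.d. and bounded by $n^{1/3}$, with mean $O(1/n)$ and variance $1+o(1)$. Centering changes their matrix by $O(1)$ in operator norm, and so changes $\sqrt\tau$ by $O(n^{-1/2})$. Standardizing and adjusting $n$ multiply $\tau$ by $1+o(1)$. Part (2), applied with $\delta/2$, now gives
$$
\mathbb P(\tau<\ell-\delta)\le e^{-ck}+e^{-n^{3/4}},
$$
which is summable. ∎
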